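\documentclass[a4paper,11pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[hidelinks]{hyperref}
\DeclarePairedDelimiter\abs{\lvert}{\rvert}
\DeclarePairedDelimiter\norm{\lVert}{\rVert}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\calU}{\mathcal{U}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dif}{\,\mathrm{d}}

\begin{document}
\title[Maximal spectral sums]{Maximal spectral sums\\ and unstable geodesics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Let $M$ be a closed Riemannian manifold whose geodesic flow has a positive Lyapunov exponent for some invariant measure.
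We prove that the maximum of $N$ partial sums of the Laplace eigenfunction expansion on $M$ can have $L^2$ operator norm of order $\log N$, the largest order possible for any orthogonal series.
Hence the Carleson--Hunt inequality fails whenever the geodesic flow has positive topological entropy, and in particular for every metric on a manifold whose fundamental group grows exponentially.
\end{abstract}
\maketitle

\section{Introduction}

The Fourier series of a square integrable function on the circle converges almost everywhere \cite{Car}, and the supremum of its partial sums is again square integrable \cite{Hun}.
The latter fact is known as the \emph{Carleson--Hunt inequality}.

One can try to carry this inequality to higher dimensions in two ways.
The first treats partial sums as modulated singular integrals.
It led through the work of Sj\"olin \cite{Sjo} and Lie \cite{Lie} to Zorin-Kranich's polynomial Carleson theorem \cite{ZK}, which holds in every dimension.
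The second treats partial sums as spectral projections of the Laplacian.
On a flat torus this is the old and still open problem of spherical summation, and the same question can be asked on any Riemannian manifold.

This article is about the second question.
The Rademacher--Menshov theorem \cite{Rad,Men} gives convergence almost everywhere on every closed manifold under a small amount of smoothness \cite{Mea}.
Zhang \cite{Zha} recently constructed metrics on the torus, arbitrarily close to a flat one, for which the expansion of some $L^2$ function diverges on a set of positive measure.
Examples with continuous functions followed in \cite{SB}.
In these works the metric is built together with the counterexample.
We take the metric as given and find an obstruction in its geodesic flow.

Let $M$ be a smooth closed connected Riemannian manifold of dimension $n+1\geq2$, and let $S_R:=\one_{[0,R]}(\sqrt{-\Delta})$.
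Put
\begin{equation}\label{eq:AN}
A_N(M):=\sup_{R_1,\dotsc,R_N}\ \sup_{\norm{f}_2=1}\norm[\Big]{\max_{1\leq k\leq N}\abs{S_{R_k}f}}_2 .
\end{equation}
The Carleson--Hunt inequality on $M$ is the assertion that $A_N(M)$ is bounded in $N$.
Orthogonality alone gives the Rademacher--Menshov bound $A_N(M)\leq 2+\log_2N$.
Let $\varphi_t$ be the geodesic flow on the unit tangent bundle $SM$, and let
\[
\chi(M):=\lim_{t\to\infty}\frac1t\log\max_{v\in SM}\norm{D\varphi_t(v)}
\]
be the maximal exponential growth rate of Jacobi fields.

\begin{theorem}\label{thm:main}
There is an absolute constant $c>0$ such that, if $\chi(M)>0$, then
\[
c\log N\leq A_N(M)\leq 2+\log_2N\qquad\text{for all }N\geq2.
\]
In particular, $\sup_R\abs{S_Rf}\notin L^2(M)$ for some $f\in L^2(M)$.
The same bounds for $A_N$ hold on every Riemannian covering of $M$.
\end{theorem}

Thus the Carleson--Hunt inequality is false in each of the following situations.
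\begin{enumerate}
\item The geodesic flow has positive topological entropy. Indeed, the entropy is at most $\chi(M)\dim SM$ by \cite[Theorem 3.2.9]{KH}.
\item The group $\pi_1(M)$ has exponential growth, as for a surface of genus at least two, and the metric is \emph{arbitrary}. The entropy is then positive by \cite{Din}.
\item The manifold is simply connected and not rationally elliptic, and the metric is arbitrary. The entropy is again positive, see \cite[Chapter 5]{Pat}.
\item The manifold is arbitrary, and the metric belongs to the $C^2$-open and dense set of smooth metrics with positive entropy found by Contreras \cite{Con}.
\item The linearized Poincar\'e map of some closed geodesic has an eigenvalue off the unit circle. This covers some integrable flows, such as that of a standard torus of revolution in $\R^3$.
\item The space is hyperbolic space of dimension at least two, or any other symmetric space of noncompact type. These spaces have compact quotients \cite{Bor}.
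\end{enumerate}

We deduce Theorem~\ref{thm:main} in Appendix~\ref{sec:deduction} from a localized lower bound.
For a measure $\nu$ on $SM$ and $U\subset M$, we write $\nu(U)$ for the measure of the set of vectors based in $U$.

\begin{theorem}\label{thm:loc}
There are absolute constants $c>0$ and $N_0$ with the following property.
Let $\nu$ be an ergodic $\varphi_t$-invariant probability measure with a positive Lyapunov exponent, and let $U,V\subset M$ be open sets with $\nu(U),\nu(V)>0$.
For every $N\geq N_0$, there are radii $R_1,\dotsc,R_N$ and a nonzero $f\in C_c^\infty(U)$ such that
\begin{equation}\label{eq:loc}
\norm[\Big]{\max_{1\leq k\leq N}\abs{S_{R_k}f}}_{L^2(V)}
\geq c\sqrt{\nu(U)\nu(V)}\,(\log N)\norm{f}_2 .
\end{equation}
\end{theorem}

In negative curvature we may take $\nu$ to be the Liouville measure, so that $U$ and $V$ can be any two balls.
By contrast, for two balls in $\R^d$ with disjoint closures, the left-hand side of \eqref{eq:loc} is $O(\norm f_2)$ uniformly in $N$.
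This is the localization principle of Carbery and Soria \cite{CS}.

Several parts of the argument come from earlier work.
\begin{enumerate}
\item The logarithm comes from a partial sum along the rows of a Toeplitz matrix, as in Menshov's example \cite{Men}.
\item High frequency waves near a geodesic are described by a Schr\"odinger equation with a quadratic potential. This is the classical Gaussian beam construction, see \cite{Ral}.
\item Propagation over long times was used in \cite[Section 4]{Zha} to obtain $L^p$ lower bounds on hyperbolic manifolds. That argument exploits the changing width of a beam, which does not affect $L^2$ norms.
\item The description of a hyperbolic quantum evolution as a sequence of Fourier transforms in single digits is familiar from quantum baker's maps \cite{SC}.
\item The idea of applying a unitary operator by changing the basis in which an auxiliary variable is observed comes from measurement-based quantum computation \cite{RB}.
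\end{enumerate}

To these we add three constructions.
\begin{enumerate}
\item In Proposition~\ref{prop:model}, we find functions on a torus whose successive partial Fourier transforms follow a prescribed path of even unimodular multipliers. This lets us readjust Menshov's example continually as the phases of the waves drift apart.
\item In Proposition~\ref{prop:scales}, we reproduce all these partial Fourier transforms by a single one-dimensional free Schr\"odinger evolution. They appear on lacunary time intervals.
\item In Proposition~\ref{prop:beam}, we use a positive Lyapunov exponent to turn the lacunary intervals into geodesic arcs of equal length. Neither symmetry nor absence of conjugate points is needed.
\end{enumerate}

Our results have two limitations.
They say nothing about flat tori or round spheres, where $\chi=0$.
Also, they disprove the strong type inequality, and we do not claim divergence on a set of positive measure.
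The amplitudes of our examples range over too many scales to contradict a weak type estimate.

\section{A model on a torus}\label{sec:model}

\subsection{General notation}
Let $\T=\R/\Z$ and $e(t)=e^{2\pi it}$.
Constants implied by $\lesssim$, $\gtrsim$, and $O$ are absolute unless a subscript indicates otherwise.
We fix $\eta\in C_c^\infty(0,1)$ with $0\leq\eta\leq1$ and $\int\eta=1/2$.

Let $K$ be an integer exceeding a large absolute constant, and let $\Lambda$ be a large parameter.
For $\tau\in[0,1]$, we define seminorms on $\C^{2K}$, and on $\C^{2K}$-valued $L^2$ functions on any measure space, by
\[
\abs{a}_\tau:=\max_{K<j\leq2K}\abs[\Big]{\sum_{k=j-K+1}^{j}e(\Lambda k\tau)a_k},
\qquad
\calN_\tau(F):=\Bigl(\int\abs{F}_\tau^2\Bigr)^{1/2}.
\]
The space $\C^{2K}$ carries the Euclidean norm, so that
\begin{equation}\label{eq:Lip}
\calN_\tau(F)\leq\sqrt K\norm{F}_2 .
\end{equation}
The quantity $\calN_\tau(F)$ does not change if we multiply $F$ by a scalar unimodular function, multiply it by an $L^2$ normalized scalar function of a new variable, or make an $L^2$ normalized change of variables.
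Its square is additive over functions with disjoint supports.

\subsection{A path of multipliers}
Let $D(\theta):=\sum_{x=0}^{K-1}e(x\theta)$.
Recall that $\int_\T D=1$ and $\norm{D}_{L^1(\T)}\gtrsim\log K$.

\begin{lemma}\label{lem:path}
If $\Lambda$ is sufficiently large in terms of $K$, then there is a function
\begin{equation}\label{eq:psi}
\psi(\tau,\theta)=\sum_{q=1}^Qa_q(\tau)(1-\cos2\pi q\theta)
\end{equation}
with real coefficients $a_q\in C_c^\infty(0,1)$ such that
\[
b(\tau):=\abs[\Big]{\int_\T e^{i\psi(\tau,\theta)}D(\theta-\Lambda\tau)\dif\theta}
\qquad\text{satisfies}\qquad
\int_0^1\eta b\gtrsim\log K .
\]
\end{lemma}

\begin{proof}
Put $G(a,\theta):=\frac12(D(\theta-a)+D(-\theta-a))$.
For any real $\psi$ that is even in $\theta$, we may replace $D(\theta-\Lambda\tau)$ by $G(\Lambda\tau,\theta)$ in the definition of $b$.
The bounded measurable choice $\psi(\tau,\theta)=-\arg G(\Lambda\tau,\theta)$ is even in $\theta$ and gives $b(\tau)=\norm{G(\Lambda\tau,\cdot)}_1$.
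For this choice, $\int\eta b\to\frac12\norm{G}_{L^1(\T^2)}$ as $\Lambda\to\infty$.
The map $(a,\theta)\mapsto(\theta-a,-\theta-a)$ preserves Haar measure on $\T^2$, so
\[
2\norm{G}_{L^1(\T^2)}=\iint\abs{D(\theta)+D(\theta')}\dif\theta'\dif\theta
\geq\int\abs{D(\theta)+1}\dif\theta\gtrsim\log K.
\]
The functions \eqref{eq:psi} are dense among the real functions in $L^2([0,1]\times\T)$ that are even in $\theta$.
Since $\int\eta b$ depends continuously on $\psi\in L^2$, the claim follows.
\end{proof}

We fix such a $\psi$ from now on. The function $b$ is continuous.

\subsection{A single circle}
The next lemma compares a modulation on an arc with a modulation of all nonzero Fourier coefficients.
The inner product of the two resulting functions has a phase of first order, while its modulus differs from $1$ only to second order.

\begin{lemma}\label{lem:circle}
Let $0<\abs\epsilon<1/2$.
There are an arc $A\subset\T$ and a unit vector $\phi\in L^2(\T)$ with the following property.
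For $\abs\zeta=1$, let $\phi^\zeta$ be obtained from $\phi$ by multiplying its values on $A$ by $\zeta$.
Let $\tilde\phi^\zeta$ be obtained from $\phi$ by multiplying its Fourier coefficients at all nonzero frequencies by $\zeta$.
Then
\begin{equation}\label{eq:circle}
\langle\phi^\zeta,\tilde\phi^\zeta\rangle
=\exp\bigl(-i\epsilon(1-\operatorname{Re}\zeta)+O(\epsilon^2)\bigr).
\end{equation}
\end{lemma}

\begin{proof}
Let $A$ have length $\sin^2\epsilon$.
The functions $g_0:=\one_{\T\setminus A}/\cos\epsilon$ and $g_1:=\one_A/\sin\epsilon$ are orthonormal, and so are
\[
\tilde g_0:=g_0\cos\epsilon+g_1\sin\epsilon,
\qquad
\tilde g_1:=-g_0\sin\epsilon+g_1\cos\epsilon .
\]
Here $\tilde g_0\equiv1$, so $\tilde g_1$ has mean zero.
Put
\[
\phi:=(g_0+ig_1)/\sqrt2=e^{i\epsilon}(\tilde g_0+i\tilde g_1)/\sqrt2 .
\]
Then $\phi^\zeta=(g_0+i\zeta g_1)/\sqrt2$ and $\tilde\phi^\zeta=e^{i\epsilon}(\tilde g_0+i\zeta\tilde g_1)/\sqrt2$.
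Their inner product equals $e^{-i\epsilon}(\cos\epsilon+i\sin\epsilon\operatorname{Re}\zeta)$, which gives \eqref{eq:circle}.
\end{proof}

\subsection{Partial Fourier transforms}
Let $\calF_l:L^2(\T^{m+1})\to L^2(\Z^l\times\T^{m+1-l})$ denote the Fourier transform in the first $l$ variables.

\begin{proposition}\label{prop:model}
There are arbitrarily large $m$ for which some $\Psi\in L^2(\T^{m+1};\C^{2K})$ with orthonormal components satisfies
\[
\calN_\tau(\calF_l\Psi)\geq\sqrt K(b(\tau)-1)
\qquad\text{whenever }0\leq l<m\text{ and }l\leq m\tau\leq l+1.
\]
\end{proposition}

\begin{proof}
Let $m=PQ$ with $P$ large.
For $j=(p-1)Q+q$, where $1\leq p\leq P$ and $1\leq q\leq Q$, put
\[
q_j:=q,\qquad \epsilon_j:=a_q((p-1)/P)-a_q(p/P).
\]
If this gives $\epsilon_j=0$, take $\epsilon_j:=P^{-2}$ instead.
Fix $l$ and $\tau$ as in the statement.
By telescoping,
\begin{equation}\label{eq:telescope}
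\psi(\tau,\theta)+\sum_{j\leq l}\epsilon_j(1-\cos2\pi q_j\theta)=O_\psi(P^{-1}),
\qquad
\sum_{j\leq m}\epsilon_j^2=O_\psi(P^{-1}).
\end{equation}
Let $A_j,\phi_j$ be given by Lemma~\ref{lem:circle} with $\epsilon=\epsilon_j$.
We first construct $\Psi$ on $\T^m\times\Z$, by setting
\[
\Psi_k(z,x):=
\begin{cases}
\prod_{j\leq m}\phi_j(z_j)&\text{if }x=k+\sum_{j\leq m}q_j\one_{A_j}(z_j),\\
0&\text{otherwise.}
\end{cases}
\]
These functions have norm $1$ and disjoint supports.
With $\zeta_j:=e(-q_j\theta)$, their Fourier transforms in $x$ are
\begin{equation}\label{eq:exact}
\sum_x\Psi_k(z,x)e(-x\theta)=e(-k\theta)\prod_{j\leq m}\phi_j^{\zeta_j}(z_j).
\end{equation}
We compare \eqref{eq:exact} with
\begin{equation}\label{eq:approx}
e(-k\theta)e^{i\psi(\tau,\theta)}\prod_{j\leq l}\tilde\phi_j^{\zeta_j}(z_j)\prod_{l<j\leq m}\phi_j^{\zeta_j}(z_j).
\end{equation}
For each $\theta$, both are unit vectors in $L^2(\T^m)$.
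By \eqref{eq:circle} and \eqref{eq:telescope}, their inner product is $1+O_\psi(P^{-1})$.
Hence their distance is $O_\psi(P^{-1/2})$.

Apply $\calF_l$ to \eqref{eq:approx} and invert the Fourier transform in $x$.
Writing $y=(p_1,\dotsc,p_l,z_{l+1},\dotsc,z_m)\in\Z^l\times\T^{m-l}$, we obtain the function
\[
G_k(y,x):=\Phi(y)\,\kappa(x-k-X(y)),
\qquad
\kappa(x):=\int_\T e^{i\psi(\tau,\theta)}e(x\theta)\dif\theta,
\]
where
\[
\Phi(y):=\prod_{j\leq l}\hat\phi_j(p_j)\prod_{j>l}\phi_j(z_j),
\qquad
X(y):=\sum_{j\leq l}q_j\one_{p_j\neq0}+\sum_{j>l}q_j\one_{A_j}(z_j).
\]
For each $y$, there are $K$ values of $x$ with $K<x-X(y)\leq2K$.
At such a point we use the index $x-X(y)$ in the maximum defining $\abs{\cdot}_\tau$, and find
\[
\abs{G(y,x)}_\tau\geq\abs{\Phi(y)}\,\abs[\Big]{\sum_{x'=0}^{K-1}e(-\Lambda x'\tau)\kappa(x')}=\abs{\Phi(y)}\,b(\tau).
\]
Since $\norm\Phi_2=1$, this gives $\calN_\tau(G)\geq\sqrt K\,b(\tau)$.
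We also have $\norm{\calF_l\Psi-G}_2\leq1$ when $P$ is large, uniformly in $l$ and $\tau$.
The required inequality follows from \eqref{eq:Lip}.

Finally, only finitely many $x$ occur in the support of $\Psi$.
Assign disjoint arcs $I_x\subset\T$ to them, and replace $\Psi$ by $\sum_x\Psi(z,x)\abs{I_x}^{-1/2}\one_{I_x}(z_{m+1})$.
This preserves orthonormality and all the numbers $\calN_\tau(\calF_l\Psi)$.
\end{proof}

\section{Separation of scales}\label{sec:scales}

We now place the variables of $\Psi$ at widely separated scales on a line.
The fast variables determine the velocity of a wave.
We attach an auxiliary variable to each scale in order to keep waves with different velocities apart.

For $\rho>1$, let
\[
\omega:=(\rho^{-j},\sqrt2\rho^{-j})_{j=1}^{m+1}\in(\R^2)^{m+1}.
\]
For $s\in\R$, let $W_\rho(s)$ be the Fourier multiplier on $(\T^2)^{m+1}$ with symbol $p\mapsto e(-\pi s(p\cdot\omega)^2)$.
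Under the substitution $\Theta\mapsto\Theta(x\omega)$, it becomes the free Schr\"odinger evolution $e^{is\partial_x^2/2}$.

\begin{proposition}\label{prop:scales}
Let $\Psi\in L^2(\T^{m+1};\C^{2K})$ have orthonormal components.
There is a trigonometric polynomial $\Theta:(\T^2)^{m+1}\to\C^{2K}$ with orthonormal components such that the following holds for all sufficiently large $\rho$.
If $0\leq l<m$ and
\begin{equation}\label{eq:window}
\rho^{2l+4/3}\leq\abs s\leq\rho^{2l+5/3},
\end{equation}
then, for every $\tau$,
\[
\int_1^2\calN_\tau(W_\rho(\beta s)\Theta)\dif\beta\geq\calN_\tau(\calF_l\Psi)-1 .
\]
\end{proposition}

\begin{proof}
By approximation, the Gram--Schmidt process, and \eqref{eq:Lip}, we may assume that $\Psi$ is a trigonometric polynomial, at the cost of an error $1/3$.
We take
\[
\Theta\bigl((z_j,w_j)_{j=1}^{m+1}\bigr):=\Psi(z)\prod_{j=1}^{m+1}c_j(w_j),
\]
where the $c_j$ are scalar trigonometric polynomials with $\norm{c_j}_2=1$, chosen inductively as follows.
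Denote by $y'$ the first $l$ pairs of variables and by $y''$ the remaining ones, and expand
\[
\Theta(y',y'')=\sum_pe(p\cdot y')\Theta_p(y'').
\]
The number $L_l$ of nonzero terms depends only on $\Psi,c_1,\dotsc,c_l$.
Put $\delta_l:=(100KL_l^2)^{-1}$, and choose $c_{l+1}$ so that its $L^2$ norm outside $[-\delta_l,\delta_l]$ is at most $\delta_l$.
Since the $c_j$ are normalized, Parseval's identity gives
\begin{equation}\label{eq:Parseval}
\sum_p\calN_\tau(\Theta_p)^2=\calN_\tau(\calF_l\Psi)^2 .
\end{equation}

Fix $l$ and $s$ satisfying \eqref{eq:window}.
Split $\omega=(\omega',\omega'')$ in the same way as the variables, and put $\xi_p:=p\cdot\omega'$.
Every frequency $p''$ of $\Theta_p$ satisfies $\abs s(p''\cdot\omega'')^2=O_\Theta(\rho^{-1/3})$.
Expanding the square in the symbol of $W_\rho$, we obtain
\begin{equation}\label{eq:transport}
W_\rho(\beta s)\Theta
=\sum_pe(p\cdot y'-\pi\beta s\xi_p^2)\,\Theta_p(y''-2\pi\beta s\xi_p\omega'')+O_\Theta(\rho^{-1/3})
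\end{equation}
uniformly for $1\leq\beta\leq2$.
For large $\rho$, the remainder changes $\calN_\tau$ by at most $1/3$.

The function $\Theta_p$ depends on $w_{l+1}$ only through the factor $c_{l+1}$.
Hence, up to an $L^2$ error $\sqrt{2K}\delta_l$, the $p$-th summand in \eqref{eq:transport} is supported where
\begin{equation}\label{eq:arc}
w_{l+1}\in2\sqrt2\pi\beta s\xi_p\rho^{-l-1}+[-\delta_l,\delta_l]\pmod1.
\end{equation}
For $p\neq\tilde p$, the difference $\xi_p-\xi_{\tilde p}$ has the form $\sum_{j\leq l}(d_j+\sqrt2d_j')\rho^{-j}$.
The integers $d_j,d_j'$ are not all zero and do not depend on $\rho$.
For large $\rho$, the first nonzero term dominates, so $\abs{\xi_p-\xi_{\tilde p}}\gtrsim_\Theta\rho^{-l}$.
Thus the centers of the two arcs \eqref{eq:arc} differ by $\beta a$, where $\abs a\gtrsim_\Theta\rho^{1/3}$.
Once $\abs a\geq1$, these arcs meet only for $\beta$ in a subset of $[1,2]$ of measure at most $8\delta_l$.

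It follows that all the arcs \eqref{eq:arc} are disjoint, except for $\beta$ in a set of measure at most $8L_l^2\delta_l$.
When they are disjoint, we restrict each summand to its own arc and use \eqref{eq:Lip} and \eqref{eq:Parseval}.
This shows that $\calN_\tau$ of the sum in \eqref{eq:transport} is at least $\calN_\tau(\calF_l\Psi)-3KL_l\delta_l$.
Since $\calN_\tau(\calF_l\Psi)\leq\sqrt2K$, the loss after integration in $\beta$ is at most
\[
3KL_l\delta_l+8\sqrt2KL_l^2\delta_l<1/3 .\qedhere
\]
\end{proof}

\section{Estimates along an unstable geodesic}\label{sec:geodesic}

Let $\nu$ be as in Theorem~\ref{thm:loc}, and let $\mu>0$ be its largest Lyapunov exponent.
For $v\in SM$, let $\gamma$ be the geodesic with $\dot\gamma(0)=v$.
In a parallel orthonormal frame of its normal bundle, normal Jacobi fields are the solutions $J:\R\to\R^n$ of
\[
J''+\mathcal R(t)J=0,
\]
where the curvature matrix $\mathcal R(t)$ is symmetric and uniformly bounded.
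The Wronskian $\langle J_1,J_2'\rangle-\langle J_1',J_2\rangle$ is constant in $t$ and defines a symplectic form on the space of solutions.

We fix a vector $v$ with the following two properties, both of which hold $\nu$-almost everywhere.
First, by Birkhoff's theorem, for every $\phi\in C(M)$ we have
\begin{equation}\label{eq:Birkhoff}
\phi(\gamma(T\,\cdot))\longrightarrow\bar\phi:=\int\phi\dif\nu
\qquad\text{weak-$*$ in }L^\infty(0,1)\text{ as }T\to\infty.
\end{equation}
Second, by Oseledets' theorem (see \cite{BP}), the space of normal Jacobi fields is a direct sum of subspaces $\mathcal E_\lambda$, indexed by the Lyapunov exponents, such that any linearly independent $J_1\in\mathcal E_{\lambda_1},\dotsc,J_p\in\mathcal E_{\lambda_p}$ satisfy
\begin{equation}\label{eq:Oseledets}
\lim_{t\to\pm\infty}\frac1t\log\abs[\big]{(J_1,J_1')(t)\wedge\dotsb\wedge(J_p,J_p')(t)}=\lambda_1+\dotsb+\lambda_p .
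\end{equation}

\subsection{Jacobi fields}
Since the Wronskian is constant, it vanishes on $\mathcal E_\lambda\times\mathcal E_{\lambda'}$ unless $\lambda+\lambda'=0$.
Hence there is a symplectic basis $Y_1,\dotsc,Y_n,Z_1,\dotsc,Z_n$ with $Y_a\in\mathcal E_{-\mu_a}$, $Z_a\in\mathcal E_{\mu_a}$, and $\mu_1=\mu$.
Let $Y(t)$ and $Z(t)$ be the matrices with columns $Y_a(t)$ and $Z_a(t)$.
Whenever $Y(t)$ is invertible, put $\Sigma(t):=Y(t)^{-1}Z(t)$.
By Cramer's rule,
\begin{equation}\label{eq:s}
s(t):=\Sigma_{11}(t)=\frac{\det(Z_1,Y_2,\dotsc,Y_n)(t)}{\det(Y_1,Y_2,\dotsc,Y_n)(t)} .
\end{equation}

\begin{lemma}\label{lem:Jacobi}
The function $s$ is defined and nonzero outside a discrete set.
As $T\to\infty$, the functions $\tau\mapsto T^{-1}\log\abs{s(T\tau)}$ converge to $2\mu\tau$ in measure on $[0,1]$.
\end{lemma}

\begin{proof}
Let $X$ be a matrix of normal Jacobi fields, along any geodesic, whose columns form a basis of a Lagrangian subspace.
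Then $X'(t_0)$ is injective on $\ker X(t_0)$.
Since the Wronskians vanish, it maps this kernel into the orthogonal complement of the range of $X(t_0)$.
Hence $\det X$ vanishes at $t_0$ to order exactly $\dim\ker X(t_0)$, and its zeros are isolated.

Suppose in addition that the columns of $(X,X')(0)$ are orthonormal in $\R^{2n}$.
The set of all such initial data, over all geodesics and frames, is compact.
On this set, the function
\[
\abs{\{t\in[0,1]:\abs{\det X(t)}\leq\delta\}}
\]
is upper semicontinuous and decreases to zero as $\delta\to0$.
By Dini's theorem, the convergence is uniform.
Also, $\abs{\det X}\leq C_M$ on $[0,1]$.

For general $X$, let $V_X(t)$ be the $n$-volume spanned by the columns of $(X,X')(t)$.
Orthonormalizing these columns at an integer time $p$, we conclude the following.
For each $\epsilon>0$, there is $\delta>0$, independent of $p$, such that
\[
\delta V_X(p)\leq\abs{\det X(t)}\leq C_MV_X(p)
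\]
for all $t\in[p,p+1]$ outside a set of measure $\epsilon$.
This applies to both determinants in \eqref{eq:s}.
By \eqref{eq:Oseledets}, the exponential growth rate of $V_X$ for the numerator exceeds that for the denominator by $2\mu$.
\end{proof}

\subsection{Beams}
On $\R\times\R^n$, consider the operator
\begin{equation}\label{eq:A}
\calA:=-i\partial_t-\tfrac12\Delta_x+\tfrac12\langle\mathcal R(t)x,x\rangle .
\end{equation}
We recall how the metaplectic representation solves the equation $\calA u=0$, see \cite[Chapter 4]{Fol}.
The symplectic matrices $\bigl(\begin{smallmatrix}Y&Z\\Y'&Z'\end{smallmatrix}\bigr)$ solve the corresponding Hamiltonian system.
They lift to unitary operators $\calU(t)$ on $L^2(\R^n)$ such that, for each Schwartz function $g$, the map $u(t):=\calU(t)g$ is smooth with values in $\calS(\R^n)$ and satisfies $\calA u=0$.
When $Y$ is invertible,
\[
\begin{pmatrix}Y&Z\\Y'&Z'\end{pmatrix}
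=\begin{pmatrix}1&0\\Y'Y^{-1}&1\end{pmatrix}
\begin{pmatrix}Y&0\\0&(Y^{-1})^{\mathsf T}\end{pmatrix}
\begin{pmatrix}1&\Sigma\\0&1\end{pmatrix}.
\]
The three factors lift to a multiplication by a quadratic phase, a change of variables, and a Fourier multiplier.
Thus
\begin{equation}\label{eq:lens}
\calU(t)g(x)=\sigma(t,x)\abs{\det Y(t)}^{-1/2}\bigl(e^{\frac i2\langle\Sigma(t)\nabla,\nabla\rangle}g\bigr)(Y(t)^{-1}x),
\end{equation}
where $\abs\sigma=1$ and $\sigma$ does not depend on $g$.

\begin{proposition}\label{prop:beam}
Let $\phi\in C(M)$ be nonnegative with $\bar\phi>0$.
For arbitrarily large $T$, there is a smooth map $u:\R\to\calS(\R^n;\C^{2K})$ with $\calA u=0$ such that
\begin{gather}
\norm[\Big]{\sum_ka_ku_k(t)}_2\leq2\abs a\qquad\text{for all }a\in\C^{2K},\ t\in\R,\label{eq:Bessel}\\
\int_0^1\phi(\gamma(T\tau))\eta(\tau)\calN_\tau(u(T\tau))\dif\tau\gtrsim\bar\phi\sqrt K\log K.\label{eq:beam}
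\end{gather}
\end{proposition}

\begin{proof}
Let $\mathcal W:=\bigcup_{l=0}^{m-1}[(l+0.7)/m,(l+0.8)/m]$.
As $m\to\infty$, the integral $\int_{\mathcal W}\eta(b-2)$ tends to $\frac1{10}\int_0^1\eta(b-2)$.
By Lemma~\ref{lem:path}, we may therefore choose $m$ and $\Psi$ in Proposition~\ref{prop:model} so that
\begin{equation}\label{eq:W}
\int_{\mathcal W}\eta(b-2)\gtrsim\log K.
\end{equation}
Let $\Theta$ be given by Proposition~\ref{prop:scales}.
Put $\rho:=e^{\mu T/m}$, and let $T\to\infty$ through values for which $\rho$ is transcendental.
The entries of $\omega$ are then linearly independent over $\mathbb Q$.

By Lemma~\ref{lem:Jacobi}, we have $\log_\rho\abs{s(T\tau)}\to2m\tau$ in measure.
Hence, for all $\tau\in\mathcal W$ outside a set whose measure tends to zero, the number $s(T\tau)$ satisfies \eqref{eq:window} with $l=\lfloor m\tau\rfloor$.
For these $\tau$, Propositions~\ref{prop:model} and~\ref{prop:scales} give
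\[
\int_1^2\calN_\tau\bigl(W_\rho(\beta s(T\tau))\Theta\bigr)\dif\beta\geq\sqrt K(b(\tau)-2).
\]
We integrate in $\tau$ and use \eqref{eq:Birkhoff} and \eqref{eq:W}.
For each large $T$, this yields some $\beta\in[1,2]$ with
\begin{equation}\label{eq:torus-beam}
\int_0^1\phi(\gamma(T\tau))\eta(\tau)\calN_\tau\bigl(W_\rho(\beta s(T\tau))\Theta\bigr)\dif\tau\gtrsim\bar\phi\sqrt K\log K.
\end{equation}

Fix $T$ and $\beta$, and let $g$ be a positive Gaussian on $\R^n$ with $\norm g_2=1$.
For a trigonometric polynomial $G$ on $(\T^2)^{m+1}$, put
\[
G^{(r)}(x):=r^{-n/2}g(x/r)\,G(\sqrt\beta\,x_1\omega).
\]
As $r\to\infty$, the image of the measure $r^{-n}g(x/r)^2\dif x$ under $x\mapsto\sqrt\beta\,x_1\omega$ converges weakly to Haar measure, as one checks on characters.
Consequently, $\calN_\tau(G^{(r)})\to\calN_\tau(G)$, and the Gram matrix of the components of $\Theta^{(r)}$ tends to the identity.

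The Fourier transform of the term of $\Theta^{(r)}$ with frequency $p$ concentrates at the point $(\sqrt\beta\,p\cdot\omega,0,\dotsc,0)$.
Therefore, whenever $Y(t)$ is invertible,
\[
\norm[\big]{e^{\frac i2\langle\Sigma(t)\nabla,\nabla\rangle}\Theta^{(r)}-\bigl(W_\rho(\beta s(t))\Theta\bigr)^{(r)}}_2\longrightarrow0 .
\]
Together with \eqref{eq:lens}, this shows that $\calN_\tau(\calU(T\tau)\Theta^{(r)})$ converges to $\calN_\tau(W_\rho(\beta s(T\tau))\Theta)$ for almost every $\tau$.
By Fatou's lemma and \eqref{eq:torus-beam}, the function $u(t):=\calU(t)\Theta^{(r)}$ satisfies \eqref{eq:beam} for large $r$.
It also satisfies \eqref{eq:Bessel}, because $\calU(t)$ is unitary.
\end{proof}

\subsection{Closed geodesics}
If $\gamma$ is closed, then a long beam around it covers itself many times.
We avoid this by moving to a nearby geodesic.

\begin{lemma}\label{lem:open}
For every $T>0$, each neighborhood of $v$ contains a vector $v'$ such that $t\mapsto\varphi_t(v')$ is injective on $[0,T]$.
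\end{lemma}

\begin{proof}
Otherwise $v$ and all nearby vectors are periodic with period at most $T$.
Let $\mathcal P$ be the Poincar\'e map of a small transversal through $v$.
There is then $k_0$ such that each point of the transversal near $v$ is fixed by some $\mathcal P^k$ with $1\leq k\leq k_0$.
Hence $\mathcal P^{k_0!}$ is the identity near $v$.
It follows that all normal Jacobi fields along $\gamma$ are bounded, contradicting $\mu>0$.
\end{proof}

\section{Proof of Theorem~\ref{thm:loc}}\label{sec:proof}

Let $K:=\lfloor N/2\rfloor$.
Choose $\phi_U\in C_c^\infty(U)$ and $\phi_V\in C_c^\infty(V)$ with values in $[0,1]$ such that $\bar\phi_U\geq\nu(U)/2$ and $\bar\phi_V\geq\nu(V)/2$.
We will choose $\Lambda$ large in terms of $K$ and $\bar\phi_V$, and then apply Proposition~\ref{prop:beam} with $\phi=\phi_V$ and a large $T$.
Let $u$ be the resulting solution.

Put
\[
w(\tau):=\eta(\tau)\phi_U(\gamma(T\tau)),
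\qquad
\alpha:=2\int_0^1w,
\qquad
\vartheta(\tau):=\int_0^\tau(w-\alpha\eta).
\]
Then $\vartheta\in C_c^\infty(0,1)$ and $w=\alpha\eta+\vartheta'$.
By \eqref{eq:Birkhoff} and the bound $\abs{\vartheta'}\leq1$,
\begin{equation}\label{eq:alpha}
\alpha\to\bar\phi_U\quad\text{and}\quad\norm\vartheta_\infty\to0\qquad\text{as }T\to\infty.
\end{equation}
For $p\in C_c^\infty(0,1)$, define
\[
F_k[p](t,x):=p(t/T)\,e(\Lambda kt/T)\,u_k(t,x).
\]
Since $\calA u_k=0$, we have
\begin{equation}\label{eq:commute}
\Bigl(\frac T{2\pi}\calA-\Lambda k\Bigr)F_k[p]=\frac1{2\pi i}F_k[p'].
\end{equation}

Take $v'$ near $v$ as in Lemma~\ref{lem:open}, with a nearby parallel frame.
Let $E_h$ be the maps of Lemma~\ref{lem:transfer} for the geodesic with initial vector $v'$.
As $v'\to v$, this geodesic and its curvature matrix converge to $\gamma$ and $\mathcal R$ uniformly on $[0,T]$.
In what follows, $T$ and $u$ are fixed, and $o(1)$ denotes a quantity that can be made arbitrarily small by first taking $v'$ close to $v$ and then taking $h$ small.

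Let
\[
B_h:=\frac{Th}{4\pi}(-\Delta-h^{-2}),
\qquad
f_k[p]:=E_hF_k[p],
\qquad
f:=\sum_{k=1}^{2K}f_k[w].
\]
By Lemma~\ref{lem:transfer}, \eqref{eq:Bessel}, and \eqref{eq:commute},
\begin{equation}\label{eq:quasi}
\norm{f_k[p]}_2\leq2\norm p_2+o(1),
\qquad
\norm[\big]{2\pi i(B_h-\Lambda k)f_k[p]-f_k[p']}_2=o(1).
\end{equation}
Moreover, $f$ is supported in $U$, and for large $T$ we have
\begin{equation}\label{eq:input}
\norm f_2^2\leq8K\int_0^1w^2+o(1)\lesssim K\bar\phi_U .
\end{equation}

For $1\leq j\leq2K$, choose $R_j$ so that $S_{R_j}=\one_{(-\infty,\Lambda(j+1/2)]}(B_h)$.
For $K<j\leq2K$, put
\[
\Pi_j:=S_{R_j}-S_{R_{j-K}}=\one_{I_j}(B_h),
\qquad
I_j:=\bigl(\Lambda(j-K+\tfrac12),\Lambda(j+\tfrac12)\bigr].
\]
The number $\Lambda k$ belongs to $I_j$ exactly when $j-K+1\leq k\leq j$.
Its distance from the endpoints of $I_j$ is at least $\Lambda/2$.
By the spectral theorem and \eqref{eq:quasi},
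\[
\norm[\big]{(\Pi_j-\one_{I_j}(\Lambda k))f_k[\eta]}_2
\leq\frac2\Lambda\norm{(B_h-\Lambda k)f_k[\eta]}_2\lesssim\Lambda^{-1}+o(1)
\]
and
\[
\norm{\Pi_jf_k[\vartheta']}_2
\leq2\pi\norm{\Pi_j(B_h-\Lambda k)f_k[\vartheta]}_2+o(1)\lesssim K\Lambda\norm\vartheta_\infty+o(1).
\]
Write $g:=(f_k[\eta])_{k=1}^{2K}$, and recall that $\abs{\cdot}_0$ is the seminorm $\abs{\cdot}_\tau$ at $\tau=0$.
Summing the errors over $j$ and $k$, we obtain
\begin{equation}\label{eq:output}
\norm[\Big]{\max_j\abs{\Pi_jf}}_{L^2(V)}
\geq\alpha\Bigl(\int_M\phi_V\abs g_0^2\Bigr)^{1/2}
-O\Bigl(\frac{\alpha K^2}\Lambda+K^3\Lambda\norm\vartheta_\infty\Bigr)-o(1).
\end{equation}

By Lemma~\ref{lem:transfer},
\[
\int_M\phi_V\abs g_0^2
=\int_0^1\phi_V(\gamma(T\tau))\eta(\tau)^2\calN_\tau(u(T\tau))^2\dif\tau+o(1).
\]
For large $T$, we have $\int_0^1\phi_V(\gamma(T\tau))\dif\tau\leq2\bar\phi_V$.
Hence, by the Cauchy--Schwarz inequality and \eqref{eq:beam}, the main term in \eqref{eq:output} is
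\[
\gtrsim\alpha(\bar\phi_VK)^{1/2}\log K.
\]
The implied constant is absolute, so the first error term in \eqref{eq:output} is absorbed by our choice of $\Lambda$.
By \eqref{eq:alpha}, the second is absorbed by our choice of $T$, and we may also assume $\alpha\geq\bar\phi_U/2$.
The last is absorbed by the choice of $v'$ and $h$.
In view of \eqref{eq:input}, we conclude that
\[
2\norm[\Big]{\max_{j\leq2K}\abs{S_{R_j}f}}_{L^2(V)}
\geq\norm[\Big]{\max_j\abs{\Pi_jf}}_{L^2(V)}
\gtrsim\bar\phi_U(\bar\phi_VK)^{1/2}\log K
\gtrsim(\bar\phi_U\bar\phi_V)^{1/2}(\log K)\norm f_2 .
\]
In particular $f\neq0$, and \eqref{eq:loc} follows.\qed

\appendix
\section{Waves near a geodesic}\label{sec:transfer}

Let $\calS_T$ be the space of compactly supported smooth maps from $(0,T)$ to $\calS(\R^n)$.
The following standard approximation is needed only for fixed $T$.

\begin{lemma}\label{lem:transfer}
Let $\gamma:[0,T]\to M$ be a unit speed geodesic in a complete Riemannian manifold of dimension $n+1$, and suppose that $\dot\gamma:[0,T]\to SM$ is injective.
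Define $\calA$ by \eqref{eq:A}, using a parallel normal frame along $\gamma$.
For small $h>0$, there are linear maps $E_h:\calS_T\to C_c^\infty(M)$ with the following properties.
\begin{enumerate}
\item The function $E_hF$ is supported within distance $h^{1/3}$ of $\{\gamma(t):F(t)\neq0\}$.
\item As $h\to0$, we have $\norm{\frac h2(-\Delta-h^{-2})E_hF-E_h\calA F}_2\to0$.
\item If $F\in\calS_T^{2K}$, $\phi\in C(M)$, and $\abs{\cdot}_*$ is a seminorm on $\C^{2K}$, then
\[
\lim_{h\to0}\int_M\phi\,\abs{E_hF}_*^2=\frac1T\int_0^T\phi(\gamma(t))\int_{\R^n}\abs{F(t,x)}_*^2\dif x\dif t .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathbf e_1,\dotsc,\mathbf e_n$ be the frame.
The map $\Gamma(t,y):=\exp_{\gamma(t)}(\sum_ay_a\mathbf e_a(t))$ is a local diffeomorphism of bounded multiplicity on a neighborhood of $[0,T]\times\{0\}$.
In these Fermi coordinates, the pulled-back metric has the expansion
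\[
g_{00}=1-\langle\mathcal R(t)y,y\rangle+O(\abs y^3),\quad
g_{0a}=O(\abs y^2),\quad
g_{ab}=\delta_{ab}+O(\abs y^2),
\]
see \cite{MM}.
In this proof, implied constants may depend on $M$, $T$, and $F$.
The Laplacian is therefore
\begin{multline*}
\bigl(1+\langle\mathcal R(t)y,y\rangle+O(\abs y^3)\bigr)\partial_t^2+\Delta_y\\
+O(\abs y^2)\partial_t\partial_y+O(\abs y^2)\partial_y^2+O(\abs y)\partial_t+O(\abs y)\partial_y .
\end{multline*}

Fix a smooth function $\zeta$ that is supported in the unit ball of $\R^n$ and equals $1$ near the origin.
Put
\[
F_h(t,y):=T^{-1/2}h^{-n/4}e^{it/h}\zeta(h^{-1/3}y)F(t,h^{-1/2}y),
\]
and define $E_hF$ by summing $F_h$ over the fibers of $\Gamma$.
This summation commutes with the Laplacian and is bounded on $L^2$.
The first property is clear.

When we estimate $F_h$ in $L^2$, each factor $y$ contributes $h^{1/2}$, each $\partial_y$ contributes $h^{-1/2}$, and each $\partial_t$ contributes $h^{-1}$.
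Terms with a derivative on $\zeta$ are smaller than every power of $h$.
It follows that
\[
(-\Delta-h^{-2})F_h=2h^{-1}(\calA F)_h+O_{L^2}(h^{-1/2}),
\]
which gives the second property.

For the third, suppose that $\gamma(t)=\gamma(t')$ with $t<t'$.
The two velocities are not equal, by hypothesis.
They are not opposite either, since then $\gamma(t+\cdot)=\gamma(t'-\cdot)$, and the velocity would vanish at $(t+t')/2$.
Hence they are linearly independent, so the pair $(t,t')$ is isolated.
Since $t'-t$ is bounded below, there are only finitely many such pairs.

Remove $\delta$-neighborhoods of the finitely many times that occur in these pairs.
For small $h$, the remaining points with $\abs y\leq h^{1/3}$ do not share their image under $\Gamma$ with any other point of that tube.
The removed part contributes $O(\delta)$ to both integrals in the third property.
As the volume density is $1+O(\abs y^2)$, the claim follows on letting $h\to0$ and then $\delta\to0$.
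\end{proof}

\section{From the localized estimate to the main theorem}\label{sec:deduction}

\begin{proof}[Proof of Theorem~\ref{thm:main} assuming Theorem~\ref{thm:loc}]
The upper bound is the Rademacher--Menshov inequality, applied to the orthogonal increments of the partial sums.

For a continuous subadditive family over a flow on a compact metric space, the uniform growth rate equals the supremum of the growth rates with respect to ergodic measures \cite{Sch}.
We apply this to $\log\norm{D\varphi_t}$.
Since $\chi(M)>0$, some ergodic invariant probability measure has a positive Lyapunov exponent.
Theorem~\ref{thm:loc} with $U=V=M$ now gives the lower bound for $N\geq N_0$.
For smaller $N$, it follows from $A_N(M)\geq1$ after decreasing $c$.

The function $f\mapsto\norm{\sup_R\abs{S_Rf}}_2$ is sublinear, and it is lower semicontinuous by Fatou's lemma.
If it were finite on all of $L^2(M)$, then it would be bounded on the unit ball by Baire's theorem.
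This would contradict $A_N(M)\to\infty$.

Finally, consider a Riemannian covering of $M$.
We repeat Section~\ref{sec:proof} with $\phi_U=\phi_V=1$, applying Lemma~\ref{lem:transfer} to a lift of the geodesic with initial vector $v'$.
The only global facts about the Laplacian used there are that it is self-adjoint and that its domain contains $C_c^\infty$.
Both hold on the covering, which is complete.
\end{proof}

\begin{thebibliography}{Con10}
\bibitem[BP07]{BP} L.~Barreira and Ya.~Pesin, \emph{Nonuniform hyperbolicity}, Cambridge University Press, 2007.
\bibitem[Bor63]{Bor} A.~Borel, Compact Clifford--Klein forms of symmetric spaces, \emph{Topology} 2 (1963), 111--122.
\bibitem[Car66]{Car} L.~Carleson, On convergence and growth of partial sums of Fourier series, \emph{Acta Math.} 116 (1966), 135--157.
\bibitem[Con10]{Con} G.~Contreras, Geodesic flows with positive topological entropy, twist maps and hyperbolicity, \emph{Ann. of Math.} 172 (2010), 761--808.
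\bibitem[CS88]{CS} A.~Carbery and F.~Soria, Almost-everywhere convergence of Fourier integrals for functions in Sobolev spaces, and an $L^2$-localisation principle, \emph{Rev. Mat. Iberoamericana} 4 (1988), 319--337.
\bibitem[Din71]{Din} E.~I.~Dinaburg, On the relations among various entropy characteristics of dynamical systems, \emph{Math. USSR Izv.} 5 (1971), 337--378.
\bibitem[Fol89]{Fol} G.~B.~Folland, \emph{Harmonic analysis in phase space}, Princeton University Press, 1989.
\bibitem[Hun68]{Hun} R.~A.~Hunt, On the convergence of Fourier series, in \emph{Orthogonal expansions and their continuous analogues}, Southern Illinois University Press, 1968, 235--255.
\bibitem[KH95]{KH} A.~Katok and B.~Hasselblatt, \emph{Introduction to the modern theory of dynamical systems}, Cambridge University Press, 1995.
\bibitem[Lie20]{Lie} V.~Lie, The polynomial Carleson operator, \emph{Ann. of Math.} 192 (2020), 47--163.
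\bibitem[Mea82]{Mea} C.~Meaney, On almost-everywhere convergent eigenfunction expansions of the Laplace--Beltrami operator, \emph{Math. Proc. Cambridge Philos. Soc.} 92 (1982).
\bibitem[Men23]{Men} D.~Menchoff, Sur les s\'eries de fonctions orthogonales, \emph{Fund. Math.} 4 (1923), 82--105.
\bibitem[MM63]{MM} F.~K.~Manasse and C.~W.~Misner, Fermi normal coordinates and some basic concepts in differential geometry, \emph{J. Math. Phys.} 4 (1963), 735--745.
\bibitem[Pat99]{Pat} G.~P.~Paternain, \emph{Geodesic flows}, Birkh\"auser, 1999.
\bibitem[Rad22]{Rad} H.~Rademacher, Einige S\"atze \"uber Reihen von allgemeinen Orthogonalfunktionen, \emph{Math. Ann.} 87 (1922), 112--138.
\bibitem[Ral76]{Ral} J.~V.~Ralston, On the construction of quasimodes associated with stable periodic orbits, \emph{Comm. Math. Phys.} 51 (1976), 219--242.
\bibitem[RB01]{RB} R.~Raussendorf and H.~J.~Briegel, A one-way quantum computer, \emph{Phys. Rev. Lett.} 86 (2001), 5188--5191.
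\bibitem[SB26]{SB} \emph{Sharp bounds and almost everywhere convergence of Bochner--Riesz means on closed manifolds}, preprint, arXiv:2612.43414.
\bibitem[SC00]{SC} R.~Schack and C.~M.~Caves, Shifts on a finite qubit string: a class of quantum baker's maps, \emph{Appl. Algebra Engrg. Comm. Comput.} 10 (2000), 305--310.
\bibitem[Sch98]{Sch} S.~J.~Schreiber, On growth rates of subadditive functions for semiflows, \emph{J. Differential Equations} 148 (1998), 334--350.
\bibitem[Sj\"o71]{Sjo} P.~Sj\"olin, Convergence almost everywhere of certain singular integrals and multiple Fourier series, \emph{Ark. Mat.} 9 (1971), 65--90.
\bibitem[Zha26]{Zha} C.~Zhang, \emph{Bochner--Riesz means and the Lusin conjecture on closed manifolds}, preprint, arXiv:2612.26928.
\bibitem[ZK21]{ZK} P.~Zorin-Kranich, Maximal polynomial modulations of singular integrals, \emph{Adv. Math.} 386 (2021), 107832.
\end{thebibliography}

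\end{document}
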